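\documentclass[a4paper,leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title[Uniqueness in symmetric convex domains]{Uniqueness for the Gelfand problem in high-dimensional cubes and symmetric convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the number of solutions of the Gelfand problem $-\Delta u=\lambda e^u$ with the Dirichlet boundary condition. In a ball of dimension $N\ge 10$, there is exactly one solution for each $\lambda$ below the extremal value. In a general convex domain, uniqueness is known for small $\lambda$, and it can fail near the extremal value.

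In this paper, we determine the whole solution set for every convex domain with the symmetries of the cube when $N\ge 200$, and for every regular polytope when $N\ge 1100$. The solution is unique for each $\lambda$ below the extremal value, the bifurcation curve never turns, and the extremal solution equals $-2\log|x|+O(1)$. The result extends to all reflection groups whose components have large rank and to a class of possibly nonconvex nonlinearities. The proof combines an a priori estimate valid for all solutions with a Hardy inequality for the $\ell^1$ norm.
\end{abstract}

\maketitle

\section{Introduction}
Let $N\ge 3$ and let $\Omega\subset\R^N$ be a bounded convex domain. This paper concerns the set of all solutions of
\begin{equation}\label{P}
\left\{
\begin{alignedat}{2}
-\Delta u&=\lambda f(u)&\quad&\text{in }\Omega,\\
u&=0&&\text{on }\partial\Omega,
\end{alignedat}
\right.
\end{equation}
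where $\lambda>0$. The function $f\in C^1([0,T))$, with $0<T\le\infty$, is assumed to satisfy
\begin{equation}
\begin{gathered}
f>0,\qquad f'\ge 0,\qquad F(s):=\int_s^T\frac{d\sigma}{f(\sigma)}<\infty,\\
q:=\sup_{0\le s<T}f'(s)F(s)<\infty.
\end{gathered}\tag{A}
\end{equation}
A \emph{solution} is a function $u\in C^2(\Omega)\cap C(\overline\Omega)$ with values in $[0,T)$ which satisfies \eqref{P}. We denote by $\lambda^*$ the supremum of those $\lambda$ for which a solution exists.

The main example is the Gelfand problem $f(u)=e^u$, for which $q=1$. Assumption (A) also covers $(1+u)^p$ with $p>1$, for which $q=p/(p-1)$, and $(1-u)^{-p}$ with $p>0$, for which $q=p/(p+1)$.

\subsection{The case of the ball}
In a ball, all solutions are radial by the theorem of Gidas, Ni, and Nirenberg \cite{GNN}, so \eqref{P} reduces to an ODE. For $f(u)=e^u$, Joseph and Lundgren \cite{JL} found that the solution curve has infinitely many turning points when $3\le N\le 9$. When $N\ge 10$, they found that there is exactly one solution for each $\lambda\in(0,\lambda^*)$, and that it blows up as $\lambda\uparrow\lambda^*$. Brezis and V\'azquez \cite{BV} related this threshold to the Hardy inequality, by which the singular solution $-2\log|x|$ is stable exactly when $N\ge 10$. Radial diagrams for more general $f$ were classified by Miyamoto \cite{Mi15,Mi18}; the limit of $f'F$ plays a central role in \cite{Mi18}.

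Following the terminology of \cite{Mi15}, we say that the bifurcation diagram of \eqref{P} is of \emph{Type II} if $0<\lambda^*<\infty$ and the following hold.
\begin{itemize}
\item There is exactly one solution $u_\lambda$ for $0<\lambda<\lambda^*$, and there is none for $\lambda\ge\lambda^*$.
\item The map $\lambda\mapsto u_\lambda\in C(\overline\Omega)$ is of class $C^1$, and $\partial_\lambda u_\lambda>0$ in $\Omega$.
\item $\max u_\lambda\to T$ as $\lambda\uparrow\lambda^*$.
\end{itemize}

\subsection{Other domains}
Much less is known when no ODE is available. In smooth star-shaped domains, the Pohozaev identity gives uniqueness for supercritical $f$ and \emph{small} $\lambda$. We refer to Schmitt \cite{Sm}, Schaaf \cite{Sa}, and Dolbeault and Sta\'nczy \cite{DS}, and to Esposito and Ghoussoub \cite{EG} for $f(u)=(1-u)^{-2}$.

Near $\lambda^*$, attention has centered on the minimal solutions and their limit, the extremal solution. D\'avila and Dupaigne \cite{DD} proved that for $f(u)=e^u$ and $N\ge 11$, the extremal solution is unbounded in small perturbations of the ball. Their paper also contains examples, due to Dancer, of thin convex domains with $N\ge10$ in which it is bounded. In that case the solution curve turns at $\lambda^*$ \cite{CR}, so convexity and high dimension alone do not imply uniqueness. Recent constructions of unbounded extremal solutions in convex domains \cite{YZ,Pre} adapt the nonlinearity to the domain. A result on the extremal solution does not by itself exclude non-minimal solutions.

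The most basic example is the cube. Shahab, Susanto, and Hatzikirou \cite{SSH} computed its bifurcation diagram for $f(u)=e^u$ up to dimension five, and they suggested that it follows the pattern of the ball in higher dimensions too. We are not aware of a published proof that the Gelfand problem has a Type II diagram in the cube, or in any domain other than a ball.

\subsection{Main results}
Our first theorem confirms this suggestion in all large dimensions.

\begin{theorem}\label{thm1}
Let $f(u)=e^u$. The bifurcation diagram of \eqref{P} is of Type II in each of the following cases.
\begin{itemize}
\item[(i)] $N\ge 200$, and $\Omega$ is invariant under permutations and sign changes of the coordinates.
\item[(ii)] $N\ge 1100$, and $\Omega$ is invariant under the symmetry group of a regular simplex centered at the origin.
\end{itemize}
In particular, it is of Type II for every regular polytope of dimension $N\ge 1100$.
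\end{theorem}

Case (i) includes the cube, the cross-polytope, and all $\ell^p$ balls. Neither smoothness of $\partial\Omega$ nor closeness to a ball is required.

Theorem \ref{thm1} is a special case of the next result. Let $G$ be a finite group generated by orthogonal reflections of $\R^N$, with no nonzero fixed vector. We denote by $m$ the smallest rank of its irreducible components. The symmetry groups of the cube and of the simplex are denoted by $B_N$ and $A_N$. Both are irreducible, so $m=N$ for them.

\begin{theorem}\label{thm2}
Assume that $f$ satisfies \textup{(A)}, that $\Omega$ is $G$-invariant, and that one of the following holds:
\begin{itemize}
\item[(a)] $G=B_N$ and $N>32q\log(2N)+8$;
\item[(b)] $m\ge 128q\log(4N)+11$.
\end{itemize}
Then the bifurcation diagram of \eqref{P} is of Type II. Moreover, there is $\theta\in[0,1)$, depending only on $G$ and $q$, such that every solution satisfies
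\begin{equation}\label{stable}
\lambda\int_\Omega f'(u)\xi^2\,dx\le\theta\int_\Omega|\nabla\xi|^2\,dx\qquad\text{for all }\xi\in H^1_0(\Omega).
\end{equation}
\end{theorem}

We do not assume that $f$ is convex. For the MEMS nonlinearity $(1-u)^{-2}$, condition (a) holds for all $N\ge 128$. We do not claim that the thresholds are optimal. In particular, the Gelfand problem in the cube remains open for $10\le N\le199$.

Let us describe the proof for $f(u)=e^u$ and $G=B_N$. In place of an explicit singular solution, we find an explicit singular upper bound which every solution obeys:
\begin{equation}\label{idea1}
\lambda e^{u(x)}\le\frac{4N^2\log(2N)}{\|x\|_1^2},\qquad \|x\|_1:=\sum_i|x_i|.
\end{equation}
This potential is too large for the classical Hardy inequality. However, we prove that
\begin{equation}\label{idea2}
\int_{\R^N}|\nabla\xi|^2\,dx\ge N^2\Big(\frac N8-1\Big)\int_{\R^N}\frac{\xi^2}{\|x\|_1^2}\,dx .
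\end{equation}
The constant in \eqref{idea2} exceeds the one in \eqref{idea1} when $N\ge 200$. Hence every solution is strictly stable, and uniqueness follows.

\subsection{Application: singular extremal solutions}
Brezis and V\'azquez \cite{BV} asked for which convex domains the extremal solution $u^*:=\lim_{\lambda\uparrow\lambda^*}u_\lambda$ is unbounded; see also \cite[Section 6]{Br}. For our domains we obtain the following description. We set $F(T)=0$.

\begin{corollary}\label{cor}
Under the assumptions of Theorem \ref{thm2}, $u^*$ belongs to $H^1_0(\Omega)$, solves $-\Delta u^*=\lambda^*f(u^*)$ in the sense of distributions, and satisfies $u^*(0)=T$. If $G$ is irreducible, then there is $C>0$ such that
\[
C^{-1}|x|^2\le F(u^*(x))\le C|x|^2\qquad\text{in }\Omega.
\]
In particular, $u^*(x)=-2\log|x|+O(1)$ in both cases of Theorem \ref{thm1}.
\end{corollary}

\subsection{Structure of the paper}
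In Section \ref{basic}, we deduce a monotonicity property of solutions from the method of moving planes. In Section \ref{apriori}, we use it to prove the a priori estimate. Section \ref{hardy} contains the Hardy inequality. The results stated above are proved in Section \ref{main}. The Appendix contains a standard fact on reflection groups.

\section{Basic properties of solutions}\label{basic}
From now on, we work under the assumptions of Theorem \ref{thm2}.

\subsection{Some notation}
Every irreducible component of $G$ has rank at least $9$. By the classification of finite reflection groups \cite[Chapter 2]{Hu}, we can identify $\R^N$ isometrically with
\[
V=V_1\times\dots\times V_k\subset\R^{n_1}\times\dots\times\R^{n_k}=\R^n,
\]
so that $G=G_1\times\dots\times G_k$ and each pair $(V_j,G_j)$ is of one of the following types.
\begin{itemize}
\item Type $B$: $V_j=\R^{n_j}$, and $G_j$ consists of the permutations of the coordinates combined with arbitrary sign changes.
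\item Type $D$: the same, with an even number of sign changes.
\item Type $A$: $V_j=\{x\in\R^{n_j}:\sum_i x_i=0\}$, and $G_j$ consists of the permutations of the coordinates.
\end{itemize}
We have $n_j\ge m$ and $n\le 2N$. The norms $\|\cdot\|_1$ and $\|\cdot\|_\infty$ refer to these coordinates, while $\nabla$, $\operatorname{div}$, and $\Delta$ act in $V$. A \emph{root} is a unit vector $\alpha\in V$ such that the reflection $s_\alpha$ in $\alpha^\perp$ belongs to $G$.

For $x=(x^1,\dots,x^k)\in V$, we set
\[
t_j(x):=\frac{\|x^j\|_1}{n_j},\qquad t(x):=\min_j t_j(x),\qquad K_x:=\operatorname{conv}(Gx).
\]
If $x\in\Omega$, then $K_x\subset\Omega$ by convexity and invariance. Finally, we define
\[
(\kappa,h):=
\begin{cases}
(1,\ \frac N8-1)&\text{in case (a)},\\[2pt]
(\frac12,\ \frac m8-\frac43)&\text{in case (b)},
\end{cases}
\qquad
\Lambda:=\frac{4\log(2n)}{\kappa^2}.
\]
In case (a) we have $n=N$ and $\Lambda=4\log(2N)$. In case (b) we have $\Lambda\le16\log(4N)$. In both cases, the assumption gives $h>0$ and
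\begin{equation}\label{theta}
\theta:=\frac{q\Lambda}{h}<1 .
\end{equation}

\subsection{The convex hull of an orbit}
We first show that $K_x$ contains a cube, or a section of a cube, whose size is comparable to $t(x)$.

\begin{lemma}\label{cube}
If $x,y\in V$ and $\|y\|_\infty\le\kappa\,t(x)$, then $y\in K_x$.
\end{lemma}

\begin{proof}
The set $K_x$ is the product of the corresponding sets for the components, so we may assume that $k=1$. By the separation theorem, it is enough to prove that
\begin{equation}\label{support}
\max_{g\in G}\,e\cdot gx\ge e\cdot y\qquad\text{for every }e\in V.
\end{equation}
Write $t=t(x)$. Let $x_1^*\ge\dots\ge x_n^*$ be the numbers $|x_i|$ in decreasing order, and define $e_i^*$ in the same way. Chebyshev's sum inequality gives
\[
S:=\sum_{i=1}^n e_i^*x_i^*\ge\frac1n\|e\|_1\|x\|_1=t\|e\|_1 .
\]
For type $B$, the maximum in \eqref{support} equals $S$. For type $D$, it is at least $S-2e_n^*x_n^*\ge(1-\frac2n)S\ge\frac12S$. Since $e\cdot y\le\kappa t\|e\|_1$, these two cases are proved.

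For type $A$, we have $\kappa=\frac12$. By the rearrangement inequality, we may assume that the coordinates of $e$, $x$, and $y$ are nonincreasing. Let $X_i$ and $Y_i$ be the sums of the first $i$ coordinates of $x$ and $y$. The sequence $X_i$ is concave, vanishes at $i=0$ and $i=n$, and has maximum $\|x\|_1/2=nt/2$. Together with $Y_n=0$ and $\|y\|_\infty\le t/2$, this gives
\[
X_i\ge\frac t2\min\{i,n-i\}\ge Y_i .
\]
Summation by parts yields
\[
e\cdot(x-y)=\sum_{i<n}(e_i-e_{i+1})(X_i-Y_i)\ge0.\qedhere
\]
\end{proof}

\subsection{Monotonicity}
Every solution is positive in $\Omega$ by the strong maximum principle. We use the following form of the theorem of \cite{GNN}, which requires no regularity of the boundary.

\begin{proposition}[{Berestycki and Nirenberg \cite[Theorem 1.3]{BN}}]\label{BN}
Let $\Omega$ be a bounded domain which is convex in the direction of a unit vector $\alpha$ and symmetric with respect to $\alpha^\perp$. Let $u\in C^2(\Omega)\cap C(\overline\Omega)$ be a positive solution of $-\Delta u=g(u)$ with $u=0$ on $\partial\Omega$, where $g$ is Lipschitz continuous. Then $u\circ s_\alpha=u$, and $\alpha\cdot\nabla u<0$ in $\{x\in\Omega:\alpha\cdot x>0\}$.
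\end{proposition}

This applies to every root and every solution of \eqref{P}. In particular, solutions are $G$-invariant. The next statement is a version of a principle of Eaton and Perlman \cite{EP} for $G$-monotone functions. We include a proof.

\begin{proposition}\label{mono}
Let $u$ be a solution of \eqref{P} and let $x\in\Omega$. Then $u\ge u(x)$ on $K_x$. In particular, $u(0)=\max u$.
\end{proposition}

\begin{proof}
Let $y$ be a minimum point of $u$ on the polytope $K_x$, and suppose that $y$ is not a vertex. Then $y$ lies in the relative interior of a face of positive dimension, which may be $K_x$ itself. By Lemma \ref{face}, this face contains a segment parallel to a root $\alpha$. We choose the sign of $\alpha$ so that $\alpha\cdot y\ge0$. For small $s>0$, the point $y+s\alpha$ belongs to $K_x$, and $u(y+s\alpha)<u(y)$ by Proposition \ref{BN}. This is a contradiction.

Hence $y\in Gx$, and so $u(y)=u(x)$. The last assertion holds because $0\in K_x$ by Lemma \ref{cube}.
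\end{proof}

\section{An a priori estimate for all solutions}\label{apriori}
We use the classical substitution $\psi=F(u)/\lambda$. For any $C^2$ function $u$ with values in $[0,T)$, the relations $F'=-1/f$ and $F''=f'/f^2$ give
\begin{equation}\label{psi}
\Delta\psi=\frac{-\Delta u}{\lambda f(u)}+f'(u)F(u)\frac{|\nabla\psi|^2}{\psi}.
\end{equation}
If $u$ is a solution of \eqref{P}, then $\psi>0$ and $\Delta\psi\ge1$.

\begin{proposition}\label{est}
Every solution of \eqref{P} satisfies
\begin{equation}\label{est1}
\frac{F(u(x))}{\lambda}\ge\frac{t(x)^2}{\Lambda}\qquad\text{for all }x\in\Omega .
\end{equation}
Consequently, wherever $t(x)>0$,
\begin{equation}\label{est2}
\lambda\max_{0\le s\le u(x)}f'(s)\le\frac{\theta h}{t(x)^2}.
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $\rho:=\kappa\,t(x)>0$. Let $D:=\{y\in V:\|y\|_\infty\le\rho\}$. By Lemma \ref{cube} and Proposition \ref{mono}, we have $D\subset K_x\subset\Omega$ and
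\[
\psi\le\psi(x)\qquad\text{on }D .
\]

For $b>0$, we consider the usual smooth approximation of the maximum,
\[
w(y):=\frac1{b^2}\log E(y),\qquad E(y):=\sum_{i=1}^n2\cosh(by_i).
\]
The Laplacian of $w$ in $\R^n$ is
\[
1-\frac{1}{b^2E^2}\sum_{i=1}^n(\partial_iE)^2\le1 .
\]
Since $w$ is convex on $\R^n$, its Laplacian in the subspace $V$ is also at most $1$. Thus $\psi-w$ is subharmonic in the interior of $D$.

We have $w(0)=b^{-2}\log(2n)$. On the boundary of $D$ in $V$, some coordinate has absolute value $\rho$, and so $w\ge\rho/b$ there. The maximum principle gives
\[
\psi(0)-\frac{\log(2n)}{b^2}\le\psi(x)-\frac\rho b .
\]
Taking $b=2\log(2n)/\rho$, we obtain
\[
\psi(x)\ge\psi(0)+\frac{\rho^2}{4\log(2n)}\ge\frac{t(x)^2}{\Lambda},
\]
which is \eqref{est1}.

If $0\le s\le u(x)$, then $f'(s)\le q/F(s)\le q/F(u(x))$. Since $q\Lambda=\theta h$, the estimate \eqref{est2} follows.
\end{proof}

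\section{A Hardy inequality for the \texorpdfstring{$\ell^1$}{l1} norm}\label{hardy}

\begin{proposition}\label{H}
For every $\xi\in H^1_0(\Omega)$,
\begin{equation}\label{Hardy}
\int_\Omega|\nabla\xi|^2\,dx\ge h\int_\Omega\frac{\xi^2}{t(x)^2}\,dx .
\end{equation}
\end{proposition}

\begin{proof}
By density and Fatou's lemma, it suffices to treat $\xi\in C_0^\infty(V)$. Since $t^{-2}\le\sum_jt_j^{-2}$, it is enough to prove the inequality in each $V_j$, with the other variables fixed, and to add the results. We therefore assume that $k=1$, so that $t=\|x\|_1/n$.

We use the standard vector field method. Let $X$ be a locally Lipschitz vector field on $V\setminus\{0\}$ which is positively homogeneous of degree $-1$. We expand $\int_V|\nabla\xi+\xi X|^2\,dx\ge0$ and integrate by parts. The origin gives no contribution because $\dim V\ge3$, and we obtain
\begin{equation}\label{field}
\int_V|\nabla\xi|^2\,dx\ge\int_V\big(\operatorname{div}X-|X|^2\big)\xi^2\,dx .
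\end{equation}

Let $P$ be the orthogonal projection of $\R^n$ onto $V$. We choose
\[
X:=\frac1t\,P\big(\varphi(y_1),\dots,\varphi(y_n)\big),\qquad y_i:=\frac{x_i}{t},\qquad\varphi(s):=\frac{s}{3+|s|}.
\]
Note that
\begin{equation}\label{mean}
\sum_{i=1}^n|y_i|=n .
\end{equation}
Almost everywhere in $V$, all coordinates are nonzero and $\nabla t=P\sigma/n$, where $\sigma_i=\operatorname{sgn}x_i$. Set $\beta_i:=\varphi(y_i)+y_i\varphi'(y_i)$. Then
\[
t^2\operatorname{div}X=\sum_{i=1}^nP_{ii}\,\varphi'(y_i)-\frac1n\,\beta\cdot P\sigma,
\qquad
t^2|X|^2\le\sum_{i=1}^n\varphi(y_i)^2 .
\]
Since $|\beta_i|=1-9(3+|y_i|)^{-2}<1$, we have $|\beta\cdot P\sigma|\le n$. For types $B$ and $D$, we have $P_{ii}=1$. For type $A$, we have $P_{ii}=1-\frac1n$, and we use $0<\varphi'\le\frac13$. It follows that
\begin{equation}\label{div}
t^2\big(\operatorname{div}X-|X|^2\big)\ge\sum_{i=1}^n\big(\varphi'(y_i)-\varphi(y_i)^2\big)-c_0,
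\end{equation}
where $c_0=1$ for types $B$ and $D$, and $c_0=\frac43$ for type $A$.

The function $\varphi'-\varphi^2$ is even. For $s\ge0$, it satisfies
\[
\varphi'(s)-\varphi(s)^2=\frac{3-s^2}{(3+s)^2}
=\frac{5-3s}{16}+\frac{3(1-s)^2(1+s)}{16(3+s)^2}\ge\frac{5-3s}{16}.
\]
By \eqref{mean}, the right-hand side of \eqref{div} is at least $\frac n8-c_0\ge h$. Inserting this into \eqref{field} proves \eqref{Hardy}.
\end{proof}

\section{The bifurcation diagram}\label{main}

\subsection{A comparison result}
The estimates of Sections \ref{apriori} and \ref{hardy} imply that every solution lies below every supersolution.

\begin{proposition}\label{comp}
Let $u$ be a solution of \eqref{P} and let $\omega\subset\Omega$ be open. Assume that $\bar u\in C^2(\omega)\cap C(\overline\omega)$ takes values in $[0,T)$ and satisfies
\[
-\Delta\bar u\ge\lambda f(\bar u)\quad\text{in }\omega,\qquad \bar u\ge u\quad\text{on }\partial\omega .
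\]
Then $u\le\bar u$ in $\omega$.
\end{proposition}

\begin{proof}
For $\varepsilon>0$, the function $\xi_\varepsilon:=(u-\bar u-\varepsilon)_+$ is Lipschitz continuous with compact support in $\omega$. Where $\xi_\varepsilon>0$, we have $u-\bar u=\xi_\varepsilon+\varepsilon$. Therefore \eqref{est2} and \eqref{Hardy} give
\begin{align*}
\int_\omega|\nabla\xi_\varepsilon|^2\,dx
&\le\lambda\int_\omega\big(f(u)-f(\bar u)\big)\xi_\varepsilon\,dx
\le\theta h\int_\omega\frac{(\xi_\varepsilon+\varepsilon)\xi_\varepsilon}{t^2}\,dx\\
&\le\theta\int_\omega|\nabla\xi_\varepsilon|^2\,dx+\varepsilon\,\theta h\,(\max u)\int_\Omega t^{-2}\,dx .
\end{align*}
The last integral is finite because each $V_j$ has dimension at least $3$. Since $\theta<1$, we conclude that $\int_\omega|\nabla\xi_\varepsilon|^2\,dx\to0$ as $\varepsilon\downarrow0$. This integral increases as $\varepsilon$ decreases, so it vanishes for every $\varepsilon$. Hence $\xi_\varepsilon=0$ for every $\varepsilon>0$.
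\end{proof}

\subsection{Proof of the main theorems}
Let $C_0$ be the space of continuous functions on $\overline\Omega$ which vanish on $\partial\Omega$. Since $\Omega$ is convex, the Dirichlet solution operator $\mathcal G=(-\Delta)^{-1}$ maps $L^\infty(\Omega)$ into $C_0\cap H^1_0(\Omega)$, and it is compact as an operator into $C_0$; see \cite[Theorem 8.29]{GT}. We extend $f$ to a positive $C^1$ function on $(-\infty,T)$. By the maximum principle and interior regularity, the solutions of \eqref{P} are exactly the zeros, with $\lambda>0$, of the $C^1$ map
\[
\Phi(\lambda,u):=u-\lambda\,\mathcal G f(u),\qquad \lambda\in\R,\quad u\in C_0,\quad\max u<T .
\]

\begin{proof}[Proof of Theorem \ref{thm2}]
The proof has three steps.

\medskip\noindent
\textbf{Step 1.} \textit{Uniqueness and nondegeneracy.}

Let $u_1$ and $u_2$ be solutions for the same $\lambda$. Proposition \ref{comp} with $\omega=\Omega$ gives both $u_1\le u_2$ and $u_2\le u_1$. Thus there is at most one solution for each $\lambda$.

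Inequality \eqref{stable} follows from \eqref{est2} and \eqref{Hardy}. If $u$ is a solution and $\partial_u\Phi(\lambda,u)\xi=0$, then $\xi\in H^1_0(\Omega)$ and $-\Delta\xi=\lambda f'(u)\xi$. Hence $\xi=0$ by \eqref{stable} and \eqref{theta}. By the Fredholm alternative, $\partial_u\Phi$ is invertible at every solution.

\medskip\noindent
\textbf{Step 2.} \textit{The solutions form a curve over $(0,\lambda^*)$.}

Let $I$ be the set of $\lambda>0$ for which a solution exists. The implicit function theorem at $(0,0)$ shows that $I$ is nonempty. By Step 1 and the same theorem, $I$ is open and the unique solution $u_\lambda$ depends on $\lambda\in I$ in a $C^1$ way. Fixing a point $x\in\Omega$ with $t(x)>0$ in \eqref{est1}, we find $\lambda\le\Lambda F(0)/t(x)^2$, so $I$ is bounded.

Let $\lambda\in I$ and $0<\mu<\lambda$. For the parameter $\mu$, the function $0$ is a subsolution and $u_\lambda$ is a supersolution. Monotone iteration gives $\mu\in I$ and $u_\mu\le u_\lambda$. Therefore $I=(0,\lambda^*)$ and $\partial_\lambda u_\lambda\ge0$. Differentiating $\Phi(\lambda,u_\lambda)=0$, we get
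\[
\partial_\lambda u_\lambda=\mathcal G\big(f(u_\lambda)+\lambda f'(u_\lambda)\partial_\lambda u_\lambda\big)>0\qquad\text{in }\Omega .
\]

\medskip\noindent
\textbf{Step 3.} \textit{Behavior as $\lambda\uparrow\lambda^*$.}

Suppose that $\max u_\lambda\le T'<T$ for all $\lambda\in I$. By the compactness of $\mathcal G$, a subsequence converges in $C_0$ to a zero of $\Phi(\lambda^*,\cdot)$. This contradicts $\lambda^*\notin I$. Since $u_\lambda$ increases with $\lambda$, it follows that $\max u_\lambda\to T$. The diagram is thus of Type II.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Here $q=1$. The function $N-32\log(2N)$ is increasing for $N\ge32$, and $32\log400<192$. Hence (a) holds for $N\ge200$. Similarly, $N-128\log(4N)$ is increasing for $N\ge128$, and $128\log4400<1075$. Hence (b) holds for $G=A_N$ and $N\ge1100$.

For $N\ge5$, the only regular polytopes are the simplex, the cube, and the cross-polytope. This gives the last assertion.
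\end{proof}

\subsection{The extremal solution}

\begin{proof}[Proof of Corollary \ref{cor}]
By Proposition \ref{mono} and Theorem \ref{thm2}, we have $u_\lambda(0)\to T$, so $u^*(0)=T$. Letting $\lambda\uparrow\lambda^*$ in \eqref{est1}, we obtain
\begin{equation}\label{lower}
F(u^*)\ge\frac{\lambda^*}{\Lambda}\,t^2\qquad\text{in }\Omega.
\end{equation}
In particular, $u^*<T$ almost everywhere.

By \eqref{est2}, we have $\lambda f(u_\lambda)\le\lambda f(0)+\theta h\,t^{-2}u_\lambda$. Testing the equation with $u_\lambda$ and using \eqref{Hardy}, we get
\[
(1-\theta)\int_\Omega|\nabla u_\lambda|^2\,dx\le\lambda^*f(0)\int_\Omega u_\lambda\,dx .
\]
By the Poincar\'e inequality, $u_\lambda$ is bounded in $H^1_0(\Omega)$. Thus $u^*\in H^1_0(\Omega)$, and the equation for $u^*$ follows by monotone convergence.

Now let $G$ be irreducible. Then $t(x)=\|x\|_1/n\ge|x|/n$, so \eqref{lower} gives the lower bound for $F(u^*)$.

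For the upper bound, put $\psi_\lambda:=F(u_\lambda)/\lambda$ and $c:=1/(2N-4q)$. This constant is positive under (a) or (b). Let $U_r$ be the open ball of radius $r$ centered at the origin. We claim that, whenever $\overline{U_r}\subset\Omega$,
\begin{equation}\label{sphere}
\min_{\partial U_r}\psi_\lambda\le cr^2+\psi_\lambda(0).
\end{equation}
To prove this, we may assume that $\delta:=\min_{\partial U_r}\psi_\lambda-cr^2>0$. Set $\bar\psi:=c|x|^2+\delta$. Since $0<\lambda\bar\psi\le F(0)$ on $\overline{U_r}$, the function $\bar u:=F^{-1}(\lambda\bar\psi)$ is well defined there, and $\bar u\ge u_\lambda$ on $\partial U_r$. By \eqref{psi},
\[
\frac{-\Delta\bar u}{\lambda f(\bar u)}\ge\Delta\bar\psi-q\,\frac{|\nabla\bar\psi|^2}{\bar\psi}\ge2Nc-4qc=1 .
\]
Proposition \ref{comp} gives $u_\lambda(0)\le\bar u(0)$, that is, $\psi_\lambda(0)\ge\delta$. This proves \eqref{sphere}.

Let $y\ne0$ be so close to the origin that $\overline{U_r}\subset\Omega$ for $r:=n|y|/\kappa$. Every $x\in\partial U_r$ satisfies $\kappa t(x)\ge|y|\ge\|y\|_\infty$. By Lemma \ref{cube}, Proposition \ref{mono}, and \eqref{sphere},
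\[
\psi_\lambda(y)\le\min_{\partial U_r}\psi_\lambda\le\frac{cn^2}{\kappa^2}|y|^2+\psi_\lambda(0).
\]
Since $\psi_\lambda(0)\to0$ as $\lambda\uparrow\lambda^*$, we obtain the upper bound near the origin. Away from the origin, it follows from $F(u^*)\le F(0)$. The last assertion is the case $F(s)=e^{-s}$.
\end{proof}

\section{Appendix}
We prove the fact used in Proposition \ref{mono}. We rely on the standard result that each closed chamber of $G$ meets every orbit in exactly one point \cite[Theorem 1.12]{Hu}.

\begin{lemma}\label{face}
Every face of $K_x$ of positive dimension, including $K_x$ itself when $x\neq0$, contains a nondegenerate segment parallel to a root.
\end{lemma}

\begin{proof}
The face is the set on which a linear function $z\mapsto e\cdot z$ attains its maximum over $K_x$, where $e=0$ is allowed. It contains two distinct points $z,z'\in Gx$. For every root $\alpha$,
\[
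e\cdot s_\alpha z=e\cdot z-2(\alpha\cdot e)(\alpha\cdot z).
\]
Hence $\alpha\cdot e>0$ implies $\alpha\cdot z\ge0$, and likewise $\alpha\cdot z'\ge0$.

Suppose that every root orthogonal to $e$ is also orthogonal to $z$. Then $(\alpha\cdot z)(\alpha\cdot z')\ge0$ for all roots $\alpha$. Any closed chamber which contains $(z+z')/2$ therefore contains both $z$ and $z'$. This is impossible, since they are distinct points of one orbit.

Thus there is a root $\alpha$ with $\alpha\cdot e=0$ and $\alpha\cdot z\ne0$. The segment from $z$ to $s_\alpha z$ lies in the face and is parallel to $\alpha$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BN} H.~Berestycki and L.~Nirenberg. On the method of moving planes and the sliding method. \emph{Bol. Soc. Brasil. Mat.}, 22:1--37, 1991.

\bibitem{Br} H.~Brezis. Some of my favorite open problems. \emph{Atti Accad. Naz. Lincei Rend. Lincei Mat. Appl.}, 34:307--335, 2023.

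\bibitem{BV} H.~Brezis and J.~L. V\'azquez. Blow-up solutions of some nonlinear elliptic problems. \emph{Rev. Mat. Univ. Complut. Madrid}, 10:443--469, 1997.

\bibitem{CR} M.~G. Crandall and P.~H. Rabinowitz. Some continuation and variational methods for positive solutions of nonlinear elliptic eigenvalue problems. \emph{Arch. Rational Mech. Anal.}, 58:207--218, 1975.

\bibitem{DD} J.~D\'avila and L.~Dupaigne. Perturbing singular solutions of the Gelfand problem. \emph{Commun. Contemp. Math.}, 9:639--680, 2007.

\bibitem{DS} J.~Dolbeault and R.~Sta\'nczy. Non-existence and uniqueness results for supercritical semilinear elliptic equations. \emph{Ann. Henri Poincar\'e}, 10:1311--1333, 2010.

\bibitem{EP} M.~L. Eaton and M.~D. Perlman. Reflection groups, generalized Schur functions, and the geometry of majorization. \emph{Ann. Probab.}, 5:829--860, 1977.

\bibitem{EG} P.~Esposito and N.~Ghoussoub. Uniqueness of solutions for an elliptic equation modeling MEMS. \emph{Methods Appl. Anal.}, 15:341--353, 2008.

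\bibitem{GNN} B.~Gidas, W.-M. Ni, and L.~Nirenberg. Symmetry and related properties via the maximum principle. \emph{Comm. Math. Phys.}, 68:209--243, 1979.

\bibitem{GT} D.~Gilbarg and N.~S. Trudinger. \emph{Elliptic partial differential equations of second order}. Springer, Berlin, 2001.

\bibitem{Hu} J.~E. Humphreys. \emph{Reflection groups and Coxeter groups}. Cambridge University Press, 1990.

\bibitem{JL} D.~D. Joseph and T.~S. Lundgren. Quasilinear Dirichlet problems driven by positive sources. \emph{Arch. Rational Mech. Anal.}, 49:241--269, 1972/73.

\bibitem{Mi15} Y.~Miyamoto. Classification of bifurcation diagrams for elliptic equations with exponential growth in a ball. \emph{Ann. Mat. Pura Appl. (4)}, 194:931--952, 2015.

\bibitem{Mi18} Y.~Miyamoto. A limit equation and bifurcation diagrams of semilinear elliptic equations with general supercritical growth. \emph{J. Differential Equations}, 264:2684--2707, 2018.

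\bibitem{Sa} R.~Schaaf. Uniqueness for semilinear elliptic problems: supercritical growth and domain geometry. \emph{Adv. Differential Equations}, 5:1201--1220, 2000.

\bibitem{Sm} K.~Schmitt. Positive solutions of semilinear elliptic boundary value problems. In \emph{Topological methods in differential equations and inclusions}, pages 447--500. Kluwer, Dordrecht, 1995.

\bibitem{SSH} M.~L. Shahab, H.~Susanto, and H.~Hatzikirou. A finite difference method with symmetry properties for the high-dimensional Bratu equation. arXiv:2410.12553, 2024.

\bibitem{YZ} B.~Yu and Y.~Zhou. Singular extremal solutions on thin ellipsoids with varying nonlinearities. arXiv:2609.06673, 2026.

\bibitem{Pre} A sufficient condition for singular extremal solutions on a prescribed domain. Preprint, arXiv:2612.08423, 2026.

\end{thebibliography}

\end{document}
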